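# Commutators close to the identity: the sharp bound, and the commutators in properly infinite von Neumann algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Popa proved that $\|[D,X]-1\|\le\varepsilon$ forces $\|D\|\|X\|\ge\frac12\log(1/\varepsilon)$, and asked whether this bound can be significantly improved. Tao conjectured that it is optimal up to a constant. We prove this conjecture. We then determine, up to absolute constants, the least value of $\|D\|\|X\|$ subject to $[D,X]=A$, for every element $A$ of every properly infinite von Neumann algebra. In particular, we characterize the commutators in these algebras.

## 1. Introduction

For an element $A$ of a Banach algebra, put
$$\gamma(A)=\inf\{\|D\|\|X\| : A=[D,X]=DX-XD\},\qquad \inf\emptyset=\infty .$$

### Previous results

Wintner and Wielandt showed that $\gamma(1)=\infty$. Popa [P] made this quantitative. In every unital Banach algebra,
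$$\|[D,X]-1\|\le\varepsilon\quad\Longrightarrow\quad \|D\|\|X\|\ge\tfrac12\log(1/\varepsilon).\tag{1}$$
A proof is also given in [T, Theorem 0.1]. Popa asked whether (1) can be significantly improved [P, Remark 2.9]. On an infinite-dimensional Hilbert space $H$, his methods give examples with $\|D\|\|X\|=O(\varepsilon^{-2})$.

Tao [T] obtained $O(\log^5(1/\varepsilon))$ and conjectured that (1) is optimal up to a constant. Krishna and Johnson [KJ] extended Tao's bound to C\*-algebras containing the Cuntz algebra $\mathcal O_2$ unitally. An unpublished note of B. Bilich, which I cite from memory, lowers the exponent to 4.

Commutators in infinite factors were studied by Brown and Pearcy [BP1, BP2] and Halpern [H]. For properly infinite von Neumann algebras with arbitrary centre, sufficient conditions are due to Brown–Pearcy–Topping [BPT], Halpern [H] and Popa [P]. In $B(H)$, Popa's theorem says that $\gamma(A)=O(1)$ if
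$$\|A\|=O(1)\quad\text{and}\quad\|A\|=O\big(\operatorname{dist}(A,\mathbb C1+K(H))^{2/3}\big).$$
He asked whether the second condition can be relaxed. Tao suggested that a condition of the form $\|A\|=O(\log^{-C}(1/\mathrm{dist}))$ might suffice, and left this open [T, Section 2].

### New results

**Theorem A.** Let $\mathcal A$ be one of the following:

1. $B(\mathfrak X)$, where $\mathfrak X$ is the $\ell_p$-sum ($1\le p\le\infty$) or $c_0$-sum of countably infinitely many copies of a nonzero real or complex Banach space. This includes all infinite-dimensional Hilbert spaces.
2. A properly infinite von Neumann algebra.
3. A C\*-algebra containing $\mathcal O_2$ unitally.

For every $0<\varepsilon\le\frac12$ there are $D,X\in\mathcal A$ with
$$\|[D,X]-1\|\le\varepsilon,\qquad \|D\|\|X\|\le 25000\,\log(1/\varepsilon).$$

Let $\mathcal M$ be a von Neumann algebra and $\mathcal I$ a maximal two-sided ideal. Write $\|A\|_{\mathcal I}$ for the norm of $A$ in $\mathcal M/\mathcal I$, and set
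$$\delta_{\mathcal I}(A)=\min_{\lambda\in\mathbb C}\|A-\lambda\|_{\mathcal I},\qquad 
\Phi_{\mathcal I}(A)=\|A\|_{\mathcal I}\log\frac{\|A\|_{\mathcal I}}{\delta_{\mathcal I}(A)},\qquad 
\Gamma(A)=\|A\|+\sup_{\mathcal I}\Phi_{\mathcal I}(A).$$
By convention, $\Phi_{\mathcal I}(A)=0$ if $A\in\mathcal I$, and $\Phi_{\mathcal I}(A)=\infty$ if $A$ is a nonzero scalar modulo $\mathcal I$.

**Theorem B.** For every properly infinite von Neumann algebra $\mathcal M$ and every $A\in\mathcal M$,
$$\tfrac18\,\Gamma(A)\le\gamma(A)\le10^{11}\,\Gamma(A).$$
In particular, $A$ is a commutator if and only if $\sup_{\mathcal I}\Phi_{\mathcal I}(A)<\infty$.

No separability is assumed, and the constants are not optimized. We note three consequences.

* **The second question of Popa and Tao.** Let $H$ be separable, and let $\|A\|_e$ be the essential norm and $\delta=\operatorname{dist}(A,\mathbb C1+K(H))$. Then
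$$\gamma(A)\asymp\|A\|+\|A\|_e\log(\|A\|_e/\delta).$$
Hence $\|A\|=O(1/\log(2+1/\delta))$ implies $\gamma(A)=O(1)$, so Tao's suggestion holds with $C=1$. The operators $\log^{-C}(1/\delta)+\delta U$, where $U$ is the bilateral shift, show that it fails for $C<1$.

* **An example with nontrivial centre.** Let $(\lambda_k)$ be bounded and $0<\varepsilon_k\le\frac12$. The element $(\lambda_k(1+\varepsilon_kU))_k$ of $\prod_kB(H)$ is a commutator exactly when $\sup_k|\lambda_k|\log(1/\varepsilon_k)<\infty$.

* **Arbitrary von Neumann algebras.** A recent preprint of Wang [W] shows that in a finite von Neumann algebra the commutators are exactly the elements with centre-valued trace zero. Together with Theorem B, this describes the commutators in every von Neumann algebra. We do not use [W] elsewhere.

### Method

We start from the idea behind the main theorem of Drnovšek and Kandić [DK, Theorem 5.3], which goes back to [BHP] and [S]. One splits the space into infinitely many copies of itself and takes one factor to be a block shift. The other factor consists of partial sums along the diagonals of the target, so the commutator telescopes.

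For a scalar target $\lambda$, the partial sums $\lambda,2\lambda,3\lambda,\dots$ are unbounded. We therefore give the shift invertible operator weights, which allows a bounded similarity at each stage of the summation. We then find an operator $V$ that can be moved to $V-a$ by $O(n)$ bounded similarities and perturbations of size $2^{-n}$. This motion cancels the growth of the partial sums, and the telescope closes into a cycle.

Shrinking a corner by diagonal similarities is a device from [P, T]. The shear and the Sylvester equations in Section 5 are standard in the subject since [BP1].

## 2. A chain from $V$ to $V-a$

In Sections 2 and 3, $\mathcal A$ is as in case 1 or 2 of Theorem A unless stated otherwise. In case 2, $\mathfrak X$ is the Hilbert space on which $\mathcal A$ acts, and direct sums are Hilbert sums. In case 1, direct sums are of the same type as the sum defining $\mathfrak X$.

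Every finite or countable direct sum of copies of $\mathfrak X$ can be identified isometrically with $\mathfrak X$. In case 2 we do this using isometries in $\mathcal A$ whose range projections sum to $1$. Bounded operator matrices with entries in $\mathcal A$ then become elements of $\mathcal A$. Different identifications give elements conjugate by an invertible isometry in $\mathcal A$. We denote this relation by $\cong$. It preserves $\gamma$.

Let $S$ and $L$ be the forward and backward shifts on $\bigoplus_{k\ge0}\mathfrak X$, so that $LS=1$. Let $W$ be the forward shift on $\bigoplus_{k\in\mathbb Z}\mathfrak X$. Put
$$V=L\oplus S,\qquad Y^{[0]}=Y\oplus0\oplus0\oplus\cdots\quad(Y\in\mathcal A).$$

Fix an integer $n\ge1$. A *step* from $T$ to $T'$ is given by an invertible $R\in\mathcal A$ such that either

* $T'=RTR^{-1}$ and $\|R\|,\|R^{-1}\|\le2$; or
* $R$ is an isometry and $\|T'-RTR^{-1}\|\le2^{-n}$.

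Write $T\overset{m}{\longleftrightarrow}T'$ if a chain of $m$ steps joins $T$ to $T'$. This relation depends only on the $\cong$-classes of $T$ and $T'$. A chain remains a chain if we reverse it, add a fixed scalar to all its terms, or take the direct sum of all its terms with a fixed operator.

**Lemma 1.** The following chains exist, and all their terms have norm at most $2$.

(a) $W\overset{n+1}{\longleftrightarrow}V$.

(b) If $\|Y\|\le\frac12$, then $S+Y^{[0]}$ and $S$ are joined by one step of the first kind, and $V\overset{n+2}{\longleftrightarrow}V\oplus Y$.

(c) $W\overset{4n+1}{\longleftrightarrow}\frac14W$.

*Proof.* Let $P,P',Q$ be contractions. Conjugation by $1\oplus\frac12$ halves the corner $Q$ in the matrix below. Doing this $n$ times and then deleting the corner gives
$$\begin{pmatrix}P&0\\Q&P'\end{pmatrix}\overset{n+1}{\longleftrightarrow}P\oplus P',\tag{2}$$
through operators of norm at most $2$.

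(a) Split $\mathbb Z$ into its negative and nonnegative parts. Then $W$ has the form in (2), with $P\cong L$ and $P'=S$.

(b) The operator $\widetilde Y=Y\oplus Y\oplus\cdots$ commutes with $S$ and $L$. Moreover $Y^{[0]}=\widetilde Y(1-SL)$ and $LY^{[0]}=0$. Put $R=1-\widetilde YL$. Then $\|R\|\le\frac32$ and $\|R^{-1}\|\le2$, and
$$R(S+Y^{[0]})=S+Y^{[0]}-\widetilde Y=S-\widetilde YSL=SR .$$
This proves the first assertion. After splitting off coordinate $0$, the operator $S+Y^{[0]}$ has the form in (2), with $P=Y$ and $P'\cong S$. Thus $S\overset{n+2}{\longleftrightarrow}S\oplus Y$. Now add the summand $L$.

(c) Let $W(s,t)$ be the weighted bilateral shift that sends coordinate $k$ to coordinate $k+1$ with weight $t$ if $k\equiv n\pmod{n+1}$, and with weight $s$ otherwise. Let $\Delta$ multiply coordinate $k$ by $2^{\bar k/n}$, where $\bar k\in\{0,\dots,n\}$ is the residue of $k$. Then $\|\Delta^{\pm1}\|\le2$ and
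$$\Delta W(s,t)\Delta^{-1}=W(2^{1/n}s,\;t/2).$$
So $n$ steps lead from $W=W(1,1)$ to $W(2,2^{-n})$. Likewise, $3n$ steps lead from $\frac14W=W(\frac14,\frac14)$ to $W(2,2^{-3n-2})$. The two endpoints differ by at most $2^{-n}$ in norm. ∎

**Lemma 2.** If $|a|\le\frac14$, then $V\overset{12n+8}{\longleftrightarrow}V-a$, through operators of norm at most $\frac94$.

*Proof.* Since $\|\frac14W\pm a\|\le\frac12$, Lemma 1 gives
$$
\begin{aligned}
V&\overset{n+2}{\longleftrightarrow}V\oplus(\tfrac14W-a)
\overset{n+1}{\longleftrightarrow}W\oplus(\tfrac14W-a)
\overset{4n+1}{\longleftrightarrow}\tfrac14W\oplus(\tfrac14W-a)\\
&\overset{4n+1}{\longleftrightarrow}\tfrac14W\oplus(W-a)
\overset{n+1}{\longleftrightarrow}\tfrac14W\oplus(V-a)
\overset{n+2}{\longleftrightarrow}V-a .
\end{aligned}
$$
The last link is Lemma 1(b) for $Y=\frac14W+a$, reversed and translated by $-a$. ∎

## 3. Telescoping around the chain

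In the next proposition, the error $E$ does not depend on $K$. This will be essential for Theorem B.

**Proposition 3.** Let $\lambda$ be a scalar, $n\ge1$, and $\rho>0$ with $\rho\ge100n|\lambda|$. There is $E\in\mathcal A$ with $\|E\|\le2^{-n}\rho$ and the following property. For every $K\in\mathcal A$ with $\|K\|\le\rho/2$,
$$(\lambda+K)\oplus(\lambda+E)=[D,X]\quad\text{for some $D,X\in M_2(\mathcal A)$ with }\|D\|\|X\|\le10\rho .$$

*Proof.* By scaling, assume $\rho=1$. Put $m=12n+10$ and $a=m\lambda$. Then $|a|\le\frac14$. Set
$$T_0=V,\qquad T_1=L\oplus(S+K^{[0]}),\qquad T_2=V,$$
and let $T_2,\dots,T_m=V-a$ be the chain of Lemma 2.

Take $R_1=1$. By Lemma 1(b), choose $R_2$ with $T_2=R_2T_1R_2^{-1}$ and $\|R_2^{\pm1}\|\le2$. Let $R_3,\dots,R_m$ implement the steps of the chain. Define
$$F_j=T_j-R_jT_{j-1}R_j^{-1}\qquad(1\le j\le m).$$
Then $F_1\cong K\oplus0$ and $F_2=0$. The operators $F_3,\dots,F_m$ have norm at most $2^{-n}$ and do not depend on $K$.

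Put $G_j=T_j+j\lambda$. Then $\|G_j\|\le\frac52$, and the choice of $a$ gives $G_m=G_0$. On the sum of $m$ copies of $\mathfrak X$, define a diagonal operator and a weighted cyclic shift:
$$G=G_1\oplus\dots\oplus G_m,\qquad B(x_1,\dots,x_m)=(R_1x_m,\,R_2x_1,\,\dots,\,R_mx_{m-1}).$$
Then $\|B^{\pm1}\|\le2$. Because $G_m=G_0$,
$$[GB^{-1},B]=G-BGB^{-1}=\bigoplus_{j=1}^m\big(G_j-R_jG_{j-1}R_j^{-1}\big)=\bigoplus_{j=1}^m(\lambda+F_j).\tag{3}$$
The right side is $\cong(\lambda+K)\oplus(\lambda+E)$, where $E=0\oplus F_2\oplus\dots\oplus F_m$. Finally, $\|GB^{-1}\|\|B\|\le\frac52\cdot2\cdot2=10$. ∎

**Proof of Theorem A.** Put $n=14+\lceil2\log_2(1/\varepsilon)\rceil$, so that $n\le25\log(1/\varepsilon)$. In cases 1 and 2, apply Proposition 3 with $\lambda=1$, $K=0$ and $\rho=100n$. This gives $\|D\|\|X\|\le1000n$. Since $n\le1.1\cdot2^{n/2}$,
$$\|[D,X]-1\|\le100n2^{-n}\le110\cdot2^{-n/2}\le\tfrac{110}{128}\,\varepsilon .$$

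In case 3 it suffices to treat $\mathcal O_2$. We use two theorems from [KP]: every separable unital exact C\*-algebra embeds unitally in $\mathcal O_2$, and any two such embeddings are approximately unitarily equivalent.

Carry out the construction above with $\mathfrak X=\ell_2$ and $K=0$. Before the identifications with $\mathfrak X$ are made, the three operators $T_{j-1},R_j,T_j$ in any one step are scalar matrices of finite propagation, indexed by a subset of $\mathbb Z^2$ and tensored with an identity. Since $\ell_\infty(\mathbb Z^2)\rtimes\mathbb Z^2$ is nuclear, they generate an exact unital C\*-algebra.

Embed each of these $m$ algebras unitally in $\mathcal O_2$. Each $T_j$ then has two images, coming from its two adjacent steps. For $T_0=T_m+a$ these are the first and last steps. The two images are approximately unitarily equivalent. Absorbing suitable unitaries into the $R_j$, we obtain elements $T_j,R_j\in\mathcal O_2$ with the same norm bounds, with $T_m=T_0-a$, and with $\|F_j\|\le1.1\cdot2^{-n}$. After rescaling, (3) gives $D,X\in M_m(\mathcal O_2)\cong\mathcal O_2$ with $\|D\|\|X\|\le1000n$ and error at most $\frac{121}{128}\varepsilon$. ∎

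## 4. Two lemmas on projections

From now on, $\mathcal M$ is a properly infinite von Neumann algebra. We use the standard comparison theory of projections [KR, Chapter 6]. Write $p^\perp=1-p$, and let $\ell(x)$ be the range projection of $x$. Call a projection $p$ *large* if $p\sim1$. Every large projection is a sum of two large projections.

Let $\mathcal I$ be an ideal. If $p\precsim q\in\mathcal I$, then $p\in\mathcal I$. In particular, $p\in\mathcal I$ implies $\ell(xp)\in\mathcal I$. Kaplansky's formula gives $p-p\wedge q\precsim q^\perp$, so
$$p\notin\mathcal I,\quad q^\perp\in\mathcal I\quad\Longrightarrow\quad p\wedge q\notin\mathcal I.\tag{4}$$
If $\mathcal I$ is maximal, then $\mathcal M/\mathcal I$ is a simple unital C\*-algebra, so central elements of $\mathcal M$ are scalars modulo $\mathcal I$.

The first lemma is well known. We include a proof for completeness.

**Lemma 4.** (a) If $\mathcal I$ is a maximal ideal and $p\notin\mathcal I$ is a projection, there is a central projection $z$ with $z^\perp\in\mathcal I$ and $pz\sim z$.

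(b) A projection that lies in no maximal ideal is large.

*Proof.* (a) There is $x=\sum_{i=1}^ka_ipb_i$ with $x-1\in\mathcal I$. Put $q=\bigvee_i\ell(a_ip)$. Then $q^\perp x=0$, so $q^\perp\in\mathcal I$. By comparison, there is a central projection $z$ with $q^\perp z\precsim pz$ and $pz^\perp\precsim q^\perp z^\perp$. Thus $pz^\perp\in\mathcal I$. It follows that $z\notin\mathcal I$, and hence $z^\perp\in\mathcal I$.

Now $z$ is the join of $k+1$ projections, each $\precsim pz$. A finite join of finite projections is finite, and $\mathcal M$ has no nonzero finite central projection. Therefore $pz$ is properly infinite. It thus contains $k+1$ orthogonal copies of itself, which gives $z\precsim pz$.

(b) Let $w$ be the sum of a maximal orthogonal family of nonzero central projections $z_i$ with $pz_i\sim z_i$. Then $pw\sim w$. If $w\ne1$, choose a maximal ideal containing $w$ and take $z$ as in (a). Then $zw^\perp\ne0$, contradicting maximality. ∎

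**Lemma 5.** Let $e_1,e_2$ be large projections and $y\in\mathcal M$. There are large projections $a\le e_1$ and $b\le e_2$ with $bya=0$.

*Proof.* Take a maximal family of pairs of nonzero projections $a_i\sim b_i$ such that

* the $a_i\le e_1$ are mutually orthogonal,
* the $b_i\le e_2$ are mutually orthogonal, and
* $b_iya_j=0$ for all $i,j$.

Put $a=\sum a_i$ and $b=\sum b_i$. Then $a\sim b$ and $bya=0$. By Lemma 4(b), it suffices to show that $a$ lies in no maximal ideal.

Suppose $a\in\mathcal I$, with $\mathcal I$ maximal. Then $b$, $\ell(ya)$ and $\ell(y^*b)$ also lie in $\mathcal I$. By (4), neither of
$$f_1=e_1\wedge a^\perp\wedge\ell(y^*b)^\perp,\qquad f_2=e_2\wedge b^\perp\wedge\ell(ya)^\perp$$
lies in $\mathcal I$. Applying Lemma 4(a) to both and multiplying the central projections, we get a central projection $z\ne0$ with $f_1z\sim z\sim f_2z$.

Note that $byf_1=0=f_2ya$. Put $x=f_2yf_1z$. To contradict maximality, it suffices to find nonzero equivalent projections $a'\le f_1z$ and $b'\le f_2z$ with $b'xa'=0$.

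If $x=0$, take $a'=f_1z$ and $b'=f_2z$. Otherwise, let $g\le f_1z$ be a nonzero spectral projection of $|x|$ on whose range $x$ is bounded below. Let $c\le z$ be its central support. Then $g\sim\ell(xg)\le f_2c$.

We may assume $\ell(xg)\ne f_2c$. Indeed, if equality holds, then $g\sim c$ is properly infinite. In that case replace $g$ by a proper subprojection equivalent to it. This keeps $c$ fixed and strictly decreases $\ell(xg)$, because $x$ is bounded below on the original range.

The nonzero projection $f_2c-\ell(xg)$ lies under the central support of $g$. So there are nonzero equivalent projections $a'\le g$ and $b'\le f_2c-\ell(xg)$. They satisfy $b'xa'=0$. ∎

## 5. Proof of Theorem B

### 5.1. The lower bound

Let $A=[D,X]$ and $t=\|D\|\|X\|$, so that $\|A\|\le2t$. Fix a maximal ideal $\mathcal I$ not containing $A$. Put $\nu=\|A\|_{\mathcal I}$ and $\delta=\delta_{\mathcal I}(A)$, and choose $\lambda$ with $\|A-\lambda\|_{\mathcal I}=\delta$.

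If $\delta\ge\nu/2$, then $\Phi_{\mathcal I}(A)\le\nu\log2\le2t$. Otherwise $|\lambda|\ge\nu/2>\delta$. Applying (1) to the images of $D/\lambda$ and $X$ in $\mathcal M/\mathcal I$ shows that $\delta>0$ and
$$t\ge\frac{|\lambda|}2\log\frac{|\lambda|}\delta\ge\frac\nu4\log\frac\nu{2\delta}.$$
Hence $\Phi_{\mathcal I}(A)\le4t+\nu\log2\le6t$. Taking the supremum over $\mathcal I$ gives $\Gamma(A)\le8t$.

### 5.2. Elements lying in every maximal ideal

These elements are commutators by [BPT]. We need a norm bound, which the argument of [DK, S] supplies.

**Lemma 6.** If $A$ lies in every maximal ideal of $\mathcal M$, then $\gamma(A)\le3\|A\|$.

*Proof.* Assume $\|A\|=1$. Let $q_j$ be the spectral projection of $A^*A+AA^*$ for $[0,16^{-j}]$. Then $\|Aq_j\|,\|q_jA\|\le4^{-j}$, and $q_j^\perp$ lies in every maximal ideal.

Choose $r_0$ with both $r_0$ and $r_0^\perp$ large. Given a large $r_{j-1}$, the projection $r_{j-1}\wedge q_j$ is large by (4) and Lemma 4(b). Split it into large projections $p_j+r_j$. Finally put $p_0=1-\sum_{j\ge1}p_j$, which is large because $p_0\ge r_0^\perp$.

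The decomposition $1=\sum_{j\ge0}p_j$ represents $A$ as a matrix $(A_{ij})$ over $\mathcal M$ with $\|A_{ij}\|\le4^{-\max(i,j)}$. Thus
$$\sum_{i,j}\|A_{ij}\|\le\sum_{k\ge0}(2k+1)4^{-k}<3 .$$
Define $Y_{ij}=\sum_{k=0}^{\min(i,j)}A_{i-k,j-k}$. The norm of each diagonal of $Y$ is at most the sum of the norms of the entries on that diagonal of $A$. Hence $\|Y\|\le3$, and $[YL,S]=Y-SYL=A$. ∎

### 5.3. The local upper bound

**Proposition 7.** Let $\mathcal I$ be a maximal ideal with $\delta_{\mathcal I}(A)>0$. There is a nonzero central projection $z$ such that, in $\mathcal Mz$,
$$\gamma(Az)\le2\cdot10^{10}\,\big(\|A\|+\Phi_{\mathcal I}(A)\big).$$

*Proof.* Fix the numbers $\alpha=\|A\|$, $\nu=\|A\|_{\mathcal I}$, $\delta=\delta_{\mathcal I}(A)$ and $\Phi=\Phi_{\mathcal I}(A)$. Choose $\lambda$ with $\|A-\lambda\|_{\mathcal I}=\delta$. Then $\delta\le\nu\le\alpha$ and $|\lambda|\le2\nu$.

We shall conjugate $A$, with bounded condition number, to a $2\times2$ matrix whose diagonal entries are both covered by Proposition 3.

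**Step 1: a corner at scale $\delta$.** By Dixmier's approximation theorem [KR, Section 8.3], the norm-closed convex hull of the unitary orbit of $A$ contains a central element. That element is scalar modulo $\mathcal I$, so $\delta\le\sup_u\|[u,A]\|_{\mathcal I}$, where $u$ ranges over the unitaries.

The real and imaginary parts of $u$ lie in the norm-closed convex hull of the symmetries $2p-1$. Therefore
$$\delta\le4\sup_p\|[p,A]\|_{\mathcal I}=4\sup_p\|p^\perp Ap\|_{\mathcal I},$$
where $p$ ranges over the projections.

Choose $p$ with $\|p^\perp Ap\|_{\mathcal I}>\delta/5$. The spectral projection $e_0\le p$ of $|p^\perp Ap|$ for $[\delta/5,\infty)$ does not lie in $\mathcal I$.

Let $q$ be the spectral projection of $|A-\lambda|$ for $[0,2\delta]$. From $2\delta q^\perp\le|A-\lambda|$ we get $\|q^\perp\|_{\mathcal I}\le\frac12$, so $q^\perp\in\mathcal I$. By (4), $e=e_0\wedge q\notin\mathcal I$. Lemma 4(a) gives a central projection $z\ne0$ with $ez\sim z$.

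From now on we work in $\mathcal Mz$ and drop $z$ from the notation. Thus $e$ is large, $\|A\|\le\alpha$, and
$$\|(A-\lambda)\xi\|\le2\delta\|\xi\|,\qquad\|e^\perp A\xi\|\ge\tfrac\delta5\|\xi\|\qquad(\xi\in\operatorname{ran}e).\tag{5}$$

**Step 2: two separated copies of the corner.** Apply Lemma 5 finitely many times, starting from the pair $(e,e)$. We obtain large projections $e_1,e_2\le e$ with $e_2we_1=0$ for every word $w$ of length at most $4$ in $A,A^*$, including the empty word.

Let $s_1$ be the join of the projections $\ell(we_1)$ over words of length at most $2$, and let $s_2=s_1^\perp$. Then
$$\ell(we_i)\le s_i\qquad(i=1,2,\ \ w\text{ of length at most }2).\tag{6}$$
Put $f_i=s_i-e_i$ and $\beta_i=e_i^\perp Ae_i$. By (6),
$$\beta_i\in f_i\mathcal Me_i,\qquad Ae_i=s_iAe_i,\qquad e_iA=e_iAs_i,\qquad\beta_i^*A=\beta_i^*As_i.\tag{7}$$

By (5), $\beta_i$ is bounded below by $\delta/5$ on the range of $e_i$. So
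$$\beta_i^\dagger=(\beta_i^*\beta_i)^{-1}\beta_i^*\in e_i\mathcal Mf_i$$
is defined, with the inverse taken in $e_i\mathcal Me_i$. It satisfies $\beta_i^\dagger\beta_i=e_i$ and $\|\beta_i^\dagger\|\le5/\delta$.

Also $f_i\ge\ell(\beta_i)\sim e_i$. Thus $e_1,e_2,f_1,f_2$ are orthogonal large projections with sum $1$.

**Step 3: parameters.** Put
$$n=20+\lceil2\log_2(\alpha/\delta)\rceil,\qquad\rho=600\alpha+200n\nu .$$
Then $\rho\ge100n|\lambda|$, and
$$2^{-n}\rho\le800n2^{-n}\alpha\le2^{10-n/2}\alpha\le\delta .$$
Since $\nu\log(\alpha/\nu)\le\alpha$, we have $n\nu\le21\nu+3\nu\log(\alpha/\delta)\le24\alpha+3\Phi$. Hence
$$\rho\le5400(\alpha+\Phi).\tag{8}$$
Let $E$ be given by Proposition 3 for these $\lambda,n,\rho$, so that $\|E\|\le\delta$. Choose isometries $v_i$ with $v_iv_i^*=e_i$, and put $E_i=v_iEv_i^*$.

**Step 4: a shear.** Define
$$Y_i=(\lambda e_i+E_i-e_iAe_i)\beta_i^\dagger\in e_i\mathcal Mf_i,\qquad Y=Y_1+Y_2 .$$
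By (5), $\|Y\|\le15$. Moreover $Y^2=0$, $Ye_i=0$, and $Y$ commutes with $s_1$ and $s_2$. The operator
$$A'=(1+Y)A(1-Y)$$
is therefore similar to $A$, and
$$\|A'\|\le256\alpha,\qquad\gamma(A)\le256^2\,\gamma(A').\tag{9}$$

We have $A'e_i=(1+Y)Ae_i$ and $e_iA'=(e_i+Y_i)A(1-Y)$. So (7) gives
$$A'e_i=s_iA'e_i,\qquad e_iA'=e_iA's_i,\qquad e_iA'e_i=e_iAe_i+Y_i\beta_i=\lambda e_i+E_i .$$
In particular, $A'$ has no entries between $e_1$ and $f_2$, and none between $e_2$ and $f_1$.

Put $P_1=e_1+f_2$ and $P_2=e_2+f_1$. Identify $P_i\mathcal MP_i$ with $M_2(\mathcal M)$, using $v_i$ on the summand $e_i$. Then $P_iA'P_i$ takes the form
$$(\lambda+K_i)\oplus(\lambda+E),\qquad\|K_i\|\le258\alpha\le\rho/2 .$$
By Proposition 3 and a rescaling of the factors, $P_iA'P_i=[D_i,X_{ii}]$ in $P_i\mathcal MP_i$, with $\|D_i\|\le1$ and $\|X_{ii}\|\le10\rho$.

**Step 5: the off-diagonal entries.** Let $D=(D_1+3P_1)+D_2$, so that $\|D\|\le4$. By Neumann series, the equations
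$$3X_{12}+D_1X_{12}-X_{12}D_2=P_1A'P_2,\qquad -3X_{21}+D_2X_{21}-X_{21}D_1=P_2A'P_1$$
have solutions $X_{ij}\in P_i\mathcal MP_j$ of norm at most $\|A'\|$. With $X=\sum_{i,j}X_{ij}$ we get $[D,X]=A'$. Thus
$$\gamma(A')\le4(10\rho+256\alpha)\le42\rho .$$
By (8) and (9), $\gamma(A)\le256^2\cdot42\cdot5400\,(\alpha+\Phi)\le2\cdot10^{10}(\alpha+\Phi)$. ∎

### 5.4. The global upper bound

Assume $0<\Gamma(A)<\infty$, as otherwise there is nothing to prove. Let $w$ be a nonzero central projection. Every maximal ideal $\mathcal J$ of $\mathcal Mw$ gives a maximal ideal $\mathcal J+\mathcal Mw^\perp$ of $\mathcal M$ with the same quotient. Hence $\Gamma(Aw)\le\Gamma(A)$, where the left side is computed in $\mathcal Mw$.

If $Aw$ lies in every maximal ideal of $\mathcal Mw$, then Lemma 6 applies to it. Otherwise $Aw\notin\mathcal J$ for some maximal ideal $\mathcal J$. Since $\Gamma(Aw)<\infty$, we have $\delta_{\mathcal J}(Aw)>0$, and Proposition 7 applies.

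In either case there are a nonzero central projection $z\le w$ and $D_z,X_z\in\mathcal Mz$ with
$$Az=[D_z,X_z],\qquad\|D_z\|\le1,\qquad\|X_z\|\le10^{11}\,\Gamma(A).$$
Since $w$ was arbitrary, a maximal orthogonal family of such projections $z$ has sum $1$. The strong sums $D=\sum_zD_z$ and $X=\sum_zX_z$ satisfy $[D,X]=A$ and $\|D\|\|X\|\le10^{11}\,\Gamma(A)$. This proves Theorem B. ∎

## References

[BHP] A. Brown, P. R. Halmos, C. Pearcy, *Commutators of operators on Hilbert space*, Canad. J. Math. 17 (1965), 695–708.

[BP1] A. Brown, C. Pearcy, *Structure of commutators of operators*, Ann. of Math. 82 (1965), 112–127.

[BP2] A. Brown, C. Pearcy, *Commutators in factors of type III*, Canad. J. Math. 18 (1966), 1152–1160.

[BPT] A. Brown, C. Pearcy, D. Topping, *Commutators and the strong radical*, Duke Math. J. 35 (1968), 853–859.

[DK] R. Drnovšek, M. Kandić, *Positive operators as commutators of positive operators*, arXiv:1707.00882.

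[H] H. Halpern, *Commutators in properly infinite von Neumann algebras*, Trans. Amer. Math. Soc. 139 (1969), 55–73.

[KJ] K. Mahesh Krishna, P. Sam Johnson, *Commutators close to the identity in unital C\*-algebras*, arXiv:2104.02035.

[KP] E. Kirchberg, N. C. Phillips, *Embedding of exact C\*-algebras in the Cuntz algebra $\mathcal O_2$*, J. Reine Angew. Math. 525 (2000), 17–53.

[KR] R. V. Kadison, J. R. Ringrose, *Fundamentals of the Theory of Operator Algebras, Vol. II*, Academic Press, 1986.

[P] S. Popa, *On commutators in properly infinite W\*-algebras*, in: Invariant Subspaces and Other Topics (Timişoara/Herculane, 1981), Oper. Theory Adv. Appl. 6, Birkhäuser, 1982, 195–207.

[S] C. Schneeberger, *Commutators on a separable $L^p$-space*, Proc. Amer. Math. Soc. 28 (1971), 464–472.

[T] T. Tao, *Commutators close to the identity*, J. Operator Theory 82 (2019), 369–382; arXiv:1805.11131.

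[W] J. Wang, *A uniform commutator bound in finite von Neumann algebras*, arXiv:2609.16932.
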